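\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\fA{\mathfrak A}

\title[The spectrum determines the decay rate of damped waves]
{The spectrum determines the decay rate of damped waves on flat tori and boxes}
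\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cox and Zuazua proved that the exponential decay rate of a damped string equals its spectral abscissa. Lebeau showed that this fails on some surfaces, where the least average of the damping along geodesics enters as a second quantity. We prove that the equality holds on flat tori and on boxes of every dimension. The damping needs only finite regularity, may change sign, and is subject to no non-degeneracy condition. More precisely, both edges of Lebeau's spectral band are limits of real parts of eigenvalues, and at least $\Lambda^{\frac{d+1}{2}-o(1)}$ eigenvalues of frequency at most $\Lambda$ lie near each edge. The proof averages the damping along geodesics, in all directions at once and up to logarithmic times. This yields a trace formula with positive coefficients.
\end{abstract}

\maketitle

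\section{Introduction}

\subsection{Background}
Let $M$ be a compact connected Riemannian manifold of dimension $d$ and let $a$ be a real continuous function on $M$. We study
\begin{equation}\label{DW}
\partial_t^2u-\Delta u+a(x)\partial_tu=0\quad\text{in }\R_+\times M,
\end{equation}
with Dirichlet or Neumann conditions if $\partial M\ne\emptyset$. The operator $\cL(u,v)=(v,\Delta u-av)$ generates a group on the energy space. This space carries the norm $(\|\nabla u\|_{L^2}^2+\|v\|_{L^2}^2)^{1/2}$, and the pairs $(\mathrm{const},0)$ are factored out when they belong to it. The resolvent of $\cL$ is compact. Set
$$
\omega(a):=\lim_{t\to+\infty}\frac1t\log\|e^{t\cL}\|,\qquad s(a):=\sup\{\Re z:z\in\Spec(\cL)\}.
$$
The best exponential decay rate of the energy is $-2\omega(a)$, and $s(a)\le\omega(a)$. Whether $s(a)=\omega(a)$ is a classical question: equality is what justifies computing or optimizing a decay rate through eigenvalues.

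On an interval, equality was proved by Cox and Zuazua \cite{CZ} for $a\geq0$ of bounded variation. In higher dimensions the geodesics play a role. Let
\begin{equation}\label{Apm}
A_-:=\lim_{T\to\infty}\min_{\gamma}\frac1T\int_0^Ta(\gamma(s))\,ds,\qquad
A_+:=\lim_{T\to\infty}\max_{\gamma}\frac1T\int_0^Ta(\gamma(s))\,ds,
\end{equation}
where $\gamma$ runs over unit speed geodesics, reflected at the boundary. For smooth $a\ge0$, Lebeau \cite{Le} proved that
\begin{equation}\label{Lebeau}
\omega(a)=\max\{s(a),-A_-/2\}.
\end{equation}
Moreover, the real parts of the eigenvalues can accumulate only in the band $[-A_+/2,-A_-/2]$; see also \cite{KT,Sj}. When $a\geq0$, the inequality $A_->0$ is the geometric control condition.

The second term in \eqref{Lebeau} cannot be dropped in general. Lebeau \cite{Le} gave a surface with $s(a)<0=\omega(a)$, and by Jin's theorem \cite{Ji} this happens on every closed hyperbolic surface for every smooth non-zero $a\geq0$ without geometric control. Flatness alone does not restore equality for wave equations with lower order terms. Renardy \cite{Re} showed that $u_{tt}=\Delta u+e^{iy}u_x$ on $\T^2$ has growth bound strictly larger than its spectral abscissa.

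This leaves the question for \eqref{DW} itself in the simplest geometries, the torus and the rectangle. There the two terms in \eqref{Lebeau} have been studied numerically and separately \cite{AsL,HH}. Eigenvalues near the edge of the band are known in special situations. One is when variables separate, as in Nonnenmacher's appendix to \cite{AL14}. Another is the work of Hitrik and Sj\"ostrand \cite{HS}, which gives full asymptotics for analytic perturbations of two-dimensional integrable systems under non-degeneracy assumptions. To our knowledge the question was open even for a general smooth damping on $\T^2$.

There are two obstacles. The operator $\cL$ is far from normal, so quasimodes need not lie near eigenvalues. Also, by Sj\"ostrand's theorem \cite{Sj}, all but a set of density zero of the eigenvalues on a flat torus have real parts converging to minus half the mean of $a$. The eigenvalues we look for are therefore exceptional.

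Averages of the damping also appear in the work of Sun \cite{Su} on polynomial decay on $\T^2$, continued in \cite{Kl,DKP}. Building on \cite{Sj,Hi}, Sun conjugates the equation by a non-unitary exponential, which replaces the damping by its average along a periodic direction. He uses this to obtain resolvent bounds and quasimodes. We use a related finite time averaging to find eigenvalues.

\subsection{The main result}
Let $\T=\R^d/\Gamma$ be a flat torus and let $\Gamma^*=\{k:k\cdot n\in2\pi\Z\text{ for all }n\in\Gamma\}$.

\begin{definition}\label{def:flat}
A \emph{flat model} consists of $\T$, a finite group $\cG$ of isometries of $\T$ containing no non-trivial translation, and a character $\sigma:\cG\to\{\pm1\}$. We consider \eqref{DW} on $\T$ for functions with $u\circ g=\sigma(g)u$ for all $g\in\cG$. A damping $a=\sum_{q\in\Gamma^*}\widehat a(q)e^{iq\cdot x}$ is \emph{admissible} if it is real and $\cG$-invariant, and
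\begin{equation}\label{H}
\sum_{q\in\Gamma^*}|q|^\delta|\widehat a(q)|<\infty\quad\text{for some }\delta\in(0,1].
\end{equation}
\end{definition}

This covers the following problems, with $A_\pm$ computed along straight lines in $\T$.
\begin{itemize}
\item Flat tori and, by Bieberbach's theorem, all closed flat manifolds, with $a\in H^m$ for some $m>d/2$.
\item Boxes $\prod_i[0,\ell_i]$ with Dirichlet or Neumann conditions and $a\in C^{2d}$ up to the boundary. Here $\cG$ is generated by the coordinate reflections. Two integrations by parts in each variable give $\widehat a(q)=O(\prod_i\langle q_i\rangle^{-2})$ for the even extension.
\item The equilateral triangle with Dirichlet or Neumann conditions and $a\in C^2$ up to the boundary. The reflected damping lies in $H^m$ for all $m<3/2$.
\end{itemize}
For $\gamma>0$, let $N^\pm_\gamma(\Lambda)$ be the number of eigenvalues $z$ of $\cL$, counted with algebraic multiplicity, such that $|\Im z|\le\Lambda$ and $|\Re z+A_\pm/2|\le\gamma$.

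\begin{thm}\label{main}
Let $d\ge2$ and let $a$ be an admissible damping on a flat model. Then
\begin{equation}\label{equality}
\omega(a)=s(a).
\end{equation}
Moreover, as $|z|\to\infty$ in $\Spec(\cL)$,
\begin{equation}\label{edges}
\limsup\Re z=-\frac{A_-}2,\qquad\liminf\Re z=-\frac{A_+}2,
\end{equation}
and for every $\gamma>0$,
\begin{equation}\label{count}
\liminf_{\Lambda\to\infty}\frac{\log N^\pm_\gamma(\Lambda)}{\log\Lambda}\ge\frac{d+1}2.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Under the same assumptions:
\begin{itemize}
\item[(a)] If $a\ge0$ and the geometric control condition fails, then a sequence of eigenvalues tending to infinity approaches the imaginary axis.
\item[(b)] The real parts of the eigenvalues converge at infinity if and only if $a$ is constant.
\end{itemize}
\end{cor}

\begin{rem}
Part (a) applies even if $a$ vanishes on a single closed geodesic only. Part (b) has no analogue on an interval, where the real parts always converge \cite{CZ}. It shows that the exceptional set in Sj\"ostrand's theorem is infinite for every non-constant admissible damping.
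\end{rem}

\begin{rem}
The proof needs the power gain provided by $\delta>0$ in \eqref{H}. It does not cover arbitrary continuous dampings or indicator functions. We prove no upper bound matching \eqref{count}, and we do not know whether every interior point of the band is a limit of real parts.
\end{rem}

\subsection{Trace formula}
Throughout the paper,
$$
b:=a-A_-,\qquad\nu:=\frac1{4(d+3)},\qquad\kappa:=\nu\delta.
$$
We write $O(\lambda^{\beta+})$ for a quantity that is $O(\lambda^{\beta+\epsilon})$ for every $\epsilon>0$. For $\theta\in\mathbb S^{d-1}$, $t\geq2$ and $W>0$, put
\begin{gather}
I_t(\theta):=\frac1{|\T|}\int_\T\exp\Big(-\frac12\int_0^tb(x-s\theta)\,ds\Big)dx>0,\notag\\
S_{t,W}(\lambda):=\sum_{\substack{n\in\Gamma\\ ||n|-t|\le1}}|n|^{-\frac{d-1}2}I_t\Big(\frac n{|n|}\Big)\,e^{-W^2(|n|-t)^2/2}\,e^{i\lambda(|n|-t)}.\label{S}
\end{gather}
Theorem \ref{main} will follow from the next result.

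\begin{thm}\label{trace}
Fix $K\ge1$ and $\eta\in(0,\kappa/3]$. For large $\lambda$ there is a family of $O(\lambda^{d+1})$ complex numbers $\mu_j$, with $|\Re\mu_j-\lambda|\le\lambda/100$ and $\Im\mu_j=O(1)$, having the following properties.
\begin{itemize}
\item[(a)] Each $z_j=-A_-/2-i\mu_j$ is an eigenvalue of $\cL$, repeated at most as often as its algebraic multiplicity.
\item[(b)] Uniformly for $\log\lambda\le t\le K\log\lambda$ and $\lambda^{1-2\eta}\le W\le\lambda^{1-\eta}$,
\begin{equation}\label{TF}
\sum_je^{-\frac{(\mu_j-\lambda)^2}{2W^2}}e^{-it\mu_j}
=c_0W\lambda^{\frac{d-1}2}\Big(S_{t,W}(\lambda)+O(\lambda^{-\eta+})\Big),
\end{equation}
where $c_0=|\cG|^{-1}|\T|(2\pi)^{-d/2}e^{-i\pi(d-1)/4}$.
\end{itemize}
\end{thm}

The essential feature is that the exponent $\eta$ does not deteriorate as $K$ grows. For large $K$, the eigenvalues at a fixed distance from the edge of the band contribute almost nothing to the left side of \eqref{TF}. The least damped closed geodesics still make the right side large.

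Deducing lower bounds on non-real spectrum from trace formulae is a well-known strategy; see \cite{SZ,JZ}. The use of logarithmic times together with positivity of the coefficients follows Jakobson and Naud \cite{JN}. What has to be supplied here is the formula for arbitrarily large $K$ and for dampings of low regularity, which the reflections in a box force upon us. There are three steps.
\begin{itemize}
\item In Section \ref{sec:red} we reduce the eigenvalue problem near frequency $\lambda$ to a finite matrix. We also introduce a class of operators whose traces obey a dispersive estimate, proved in Appendix \ref{app}.
\item In Section \ref{sec:av} we average the damping within this class. A direct perturbation series would lose a factor $e^{Ct}=\lambda^{CK}$, and averaging reduces this loss to $\lambda^{0+}$.
\item In Section \ref{sec:tr} we prove Theorem \ref{trace}.
\end{itemize}
Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:end}.

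\section{A priori bounds and reduction to a finite matrix}\label{sec:red}

\subsection{The least average of the damping}
The function $T\mapsto\min_{x,\theta}\int_0^Tb(x+s\theta)\,ds$ is superadditive, so the first limit in \eqref{Apm} is also a supremum. Hence this minimum is at most $0$ for all $T$, and for every $\epsilon>0$,
\begin{equation}\label{lower}
\int_0^tb(x+s\theta)\,ds\ge-C_\epsilon-\epsilon t\qquad(t\ge0,\ x\in\T,\ \theta\in\mathbb S^{d-1}).
\end{equation}
We first record the known half of the theorem.

\begin{lem}\label{ess}
We have $\omega(a)\le\max\{s(a),-A_-/2\}$. For every $\epsilon>0$, only finitely many eigenvalues satisfy $\Re z\ge-A_-/2+\epsilon$.
\end{lem}

\begin{proof}
Let $a$ be smooth and real on $\T$, and use the variables $\partial_tu\pm i|D|u$. By geometric optics, modulo a compact operator, $e^{t\cL}$ is the free wave group composed with a diagonal pseudodifferential operator of order zero. The principal symbols of the latter are $\exp(-\frac12\int_0^ta(x\pm s\theta)\,ds)$; see \cite{KT,Le}. The essential norm therefore satisfies
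$$
\|e^{t\cL}\|_{\rm ess}\le\max_{x,\theta}\exp\Big(-\frac12\int_0^ta(x+s\theta)\,ds\Big).
$$
For fixed $t$, both sides are continuous in $a$ for the uniform norm, by Duhamel's formula. So the bound holds for continuous $a$, and it passes to the invariant subspace defined by $\sigma$. Thus the essential growth bound $\omega_{\rm ess}$ is at most $-A_-/2$. Finally, $\omega=\max\{s,\omega_{\rm ess}\}$, and the spectrum in $\{\Re z\ge w\}$ is finite for every $w>\omega_{\rm ess}$ \cite[Corollary IV.2.11]{EN}.
\end{proof}

\begin{lem}\label{closed}
For every $\epsilon>0$ there are $n_0\in\Gamma\setminus\{0\}$ and $c>0$ such that $I_t(n_0/|n_0|)\ge ce^{-\epsilon t}$ whenever $t$ is a positive integer multiple of $|n_0|$.
\end{lem}

\begin{proof}
Take a weak limit of the uniform measures on minimizing segments of length $T\to\infty$. It is an invariant probability measure on $\T\times\mathbb S^{d-1}$ for which $b$ has integral at most $0$. By Birkhoff's theorem there is $(x_0,\theta_0)$ with $\lim T^{-1}\int_0^Tb(x_0+s\theta_0)\,ds\le0$.

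By recurrence, there are arbitrarily large $T$ for which $T\theta_0$ is arbitrarily close to some $n_0\in\Gamma$. For $0\le s\le1$, the points $x_0+sn_0$ and $x_0+sT\theta_0$ are at distance at most $|n_0-T\theta_0|$. By uniform continuity, we can choose $n_0$ so that $\int_0^1b(x+sn_0)\,ds\le2\epsilon$ for all $x$ in a ball around $x_0$. Restricting the integral defining $I_t$ to this ball proves the lemma.
\end{proof}

\subsection{A class of operators}
Choose a smooth function $F_0$ on $[0,\infty)$ with $F_0(r)=r$ on $[\frac12,2]$, such that $F_0'$ is non-decreasing and equals $r$ near $0$ and for large $r$. Then $\rho_0(\xi):=F_0(|\xi|)$ is smooth, and its derivatives of order at least two are bounded. There is $c_1>0$ such that for every $\xi$,
\begin{equation}\label{hess}
\rho_0''(\xi)\ge c_1(\mathrm{Id}-e\otimes e)\quad\text{for some unit vector }e.
\end{equation}
Put $\rho(k):=\lambda\rho_0(k/\lambda)$. Let $\chi(k)$ and $\chi_1(k)$ be fixed smooth, compactly supported, radial functions of $k/\lambda$ with values in $[0,1]$. We require
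$$
\operatorname{supp}\chi\subset\{\tfrac\lambda2<|k|<2\lambda\},\quad
\chi=1\text{ on }\{\tfrac{2\lambda}3\le|k|\le\tfrac{3\lambda}2\},\quad
\chi_1=1\text{ on }\{|k|\le2\lambda\}.
$$
Thus $\rho(k)=|k|$ on $\operatorname{supp}\chi$.

Let $N:=2d+2$. For a function $m$ on $\R^d$, set
$$
|m|_\lambda:=\sum_{|\alpha|\le N}\frac{\lambda^{|\alpha|/2}}{\alpha!}\|\partial^\alpha m\|_{L^\infty}.
$$
This norm is submultiplicative and invariant under translations.

\begin{definition}
An \emph{elementary operator of duration $t\geq0$} on $L^2(\T)$ is an operator
$$
e^{iq\cdot x}m(D)e^{-i\Phi(D)},\qquad\Phi(k)=\sum_{j=1}^Js_j\rho(k+p_j),
$$
where $q,p_j\in\Gamma^*$, $s_j\ge0$ and $\sum_js_j=t$. The class $\fA_t$ consists of the sums or integrals $T$ of such operators for which the corresponding sum or integral of $|m|_\lambda$ is finite. We denote by $[T]_t$ the infimum of this quantity over all representations of $T$.
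\end{definition}

Since $m(D)e^{iq\cdot x}=e^{iq\cdot x}m(D+q)$, we have
$$
[TT']_{t+t'}\le[T]_t[T']_{t'},\qquad\|T\|_{L^2\to L^2}\le[T]_t.
$$
Multiplication by $b$ satisfies $[b]_0\le\sum_q|\widehat b(q)|$. It is a classical observation that potentials with summable Fourier transform preserve dispersion term by term in Duhamel's series \cite{JSS}. We need the following version for traces, in which $g^*u=u\circ g$.

\begin{prop}\label{disp}
There is $C>0$ such that for $\lambda\geq1$, $t\ge1$ and $T\in\fA_t$,
$$
|\tr(T\chi_1(D))|\le Ct^C\lambda^{\frac{d+1}2}[T]_t,\qquad
|\tr(g^*T\chi_1(D))|\le Ct^C\lambda^{\frac d2}[T]_t
$$
for every $g\in\cG\setminus\{\mathrm{id}\}$.
\end{prop}

The proof is in Appendix \ref{app}.

\subsection{The effective matrix}
Write $z=-A_-/2-i\mu$. The stationary operator becomes
$$
P(\mu):=-\Delta+z^2+za=-\Delta-\mu^2-i\mu b_\mu,\qquad b_\mu:=b-\frac{iA_-(A_-+2b)}{4\mu}.
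$$
Let $\cD:=\{|\mu-\lambda|<\lambda/8\}$ and
$$
r_\mu(k):=\frac{1-\chi(k)^2}{|k|^2-\mu^2}-\frac{\chi(k)^2}{2\mu(|k|+\mu)}.
$$
For $|\mu-\lambda|<\lambda/6$, this function is holomorphic in $\mu$ and $|r_\mu|_\lambda=O(\lambda^{-2})$. For large $\lambda$ we can therefore define, by a Neumann series,
$$
\mathcal J(\mu):=(1-i\mu r_\mu(D)b_\mu)^{-1}\chi(D),\qquad B(\mu):=\tfrac12\chi(D)b_\mu\mathcal J(\mu).
$$
The series and Cauchy's formula give, uniformly on $\cD$,
\begin{equation}\label{B}
\big[B(\mu)-\tfrac12\chi(D)b\chi(D)\big]_0+[B'(\mu)]_0=O(\lambda^{-1}).
\end{equation}
Fix $C_0$, independent of $\lambda$, with $\|B(\mu)\|\le C_0-1$ on $\cD$.

Let $\Pi:=|\cG|^{-1}\sum_g\sigma(g)g^*$ be the projector onto the functions of type $\sigma$. It commutes with all the operators just defined. Let $\cE$ be the space of functions of type $\sigma$ with frequencies in $\{\chi\ne0\}$; its dimension is $O(\lambda^d)$. Set
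$$
X(\mu):=i\rho(D)-i\mu+B(\mu),\qquad F(\mu):=\det\big(X(\mu)|_\cE\big).
$$
Note that
\begin{equation}\label{Xinv}
\|X(\mu)^{-1}\|\le1\quad\text{for }\mu\in\cD,\ |\Im\mu|\ge C_0.
\end{equation}

\begin{lem}\label{zeros}
If $F$ has a zero of order $m$ at $\mu_0\in\cD$, then $-A_-/2-i\mu_0$ is an eigenvalue of $\cL$ of algebraic multiplicity at least $m$.
\end{lem}

\begin{proof}
Let $v\in\cE$ and $u=\mathcal J(\mu)v$. Then $u=\chi(D)v+i\mu r_\mu(D)b_\mu u$, so $u\in H^2$. We have
$$
(|k|^2-\mu^2)r_\mu(k)=1-\frac{\chi(k)^2(|k|+\mu)}{2\mu}.
$$
Applying $-\Delta-\mu^2$ to $u$ therefore gives
\begin{equation}\label{intertwine}
P(\mu)\mathcal J(\mu)v=-i(|D|+\mu)\chi(D)X(\mu)v.
\end{equation}
By the local Smith normal form, there are holomorphic $\cE$-valued functions $v_l(\mu)$, linearly independent at $\mu_0$, such that $Xv_l$ vanishes at $\mu_0$ to order $m_l$ and $\sum m_l=m$. As $\mathcal J(\mu_0)$ is injective on $\cE$, the functions $u_l=\mathcal Jv_l$ are linearly independent at $\mu_0$. By \eqref{intertwine},
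$$
(\cL-z)(u_l,zu_l)=(0,-Pu_l)
$$
vanishes to order $m_l$. The Taylor coefficients of $(u_l,zu_l)$ in $z$ thus form Jordan chains of lengths $m_l$ with independent eigenvectors. The eigenvalue is non-zero, so factoring out the constants does not affect it.
\end{proof}

\section{Averaging over logarithmic times}\label{sec:av}

In this section $K$ is fixed and arbitrary, and all estimates are uniform for $0\le t\le K\log\lambda$ and $\mu\in\cD$. We approximate
$$
U_\mu(t):=\exp\big(-t(i\rho(D)+B(\mu))\big).
$$
Let $b^\lambda:=\sum_{|q|\le\lambda^\nu}\widehat b(q)e^{iq\cdot x}$. By \eqref{H},
\begin{equation}\label{tail}
\|b-b^\lambda\|_{L^\infty}\leq[b-b^\lambda]_0=O(\lambda^{-\kappa}).
\end{equation}
Define
$$
G_t(x,k):=\frac{\chi(k)^2}2\int_0^tb^\lambda\big(x-s\nabla\rho(k)\big)\,ds,\qquad f_t:=e^{-G_t}.
$$
Then $f_0=1$ and
\begin{equation}\label{transport}
\partial_tf_t+\nabla\rho(k)\cdot\nabla_xf_t+\tfrac12\chi(k)^2b^\lambda f_t=0.
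\end{equation}

\begin{rem}
Suppose that $\chi(k)=1$ and that $\theta=k/|k|$ is a periodic direction. Let $\bar b$ be the average of $b^\lambda$ along $\theta$, and let $A$ solve the cohomological equation $2\theta\cdot\nabla A=b^\lambda-\bar b$. Then
$$
G_t=\tfrac t2\bar b+A(x)-A(x-t\theta).
$$
So $f_t$ describes the averaged evolution conjugated by $e^{A}$, which is the normal form of \cite[Section 5]{Su}. The finite time version $G_t$ makes sense in all directions and involves no small divisors.
\end{rem}

For a symbol $f(x,k)=\sum_q\widehat f(q,k)e^{iq\cdot x}$, put
$$
\Op(f):=\sum_qe^{iq\cdot x}\widehat f(q,D),\qquad\nn f:=\sum_q|\widehat f(q,\cdot)|_\lambda.
$$
Then $[\Op(f)]_0\le\nn f$ and $\nn{f\tilde f}\le\nn f\,\nn{\tilde f}$.

\begin{lem}\label{symbol}
We have $\nn{f_t}+\nn{\partial_tf_t}=O(\lambda^{0+})$ and $\nn{\Delta_xf_t}=O(\lambda^{2\nu+})$.
\end{lem}

\begin{proof}
For $|q|\le\lambda^\nu$ and $0\le s\le K\log\lambda$, each $k$-derivative of $\chi(k)^2e^{-isq\cdot k/|k|}$ costs $O(\lambda^{\nu-1+})$. Hence, for large $\lambda$,
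\begin{equation}\label{two}
\big|\chi^2e^{-isq\cdot\nabla\rho}\big|_\lambda\le2.
\end{equation}
Given $\epsilon>0$, choose $Q$ with $\sum_{|q|>Q}|\widehat b(q)|\le\epsilon$. Split $G_t=G^0_t+G^1_t$ according to whether $|q|\le Q$ or $|q|>Q$. By \eqref{two}, $\nn{G^1_t}\le\epsilon t$, so $\nn{e^{-G_t^1}}\le e^{\epsilon t}$.

The part $G_t^0$ is real and comes from a fixed trigonometric polynomial within $\epsilon$ of $b$. By \eqref{lower} and $0\le\chi\le1$, we have $G_t^0\ge-C_\epsilon-\epsilon t$. Therefore
$$
|\partial_x^\beta\partial_k^\alpha e^{-G^0_t}|\le C_\epsilon'(1+t)^C\lambda^{-|\alpha|}e^{\epsilon t},\qquad|\alpha|\le N,\ |\beta|\le d+1.
$$
Summing the Fourier coefficients gives $\nn{e^{-G_t^0}}\le C_\epsilon''(1+t)^Ce^{\epsilon t}$. Since $e^{2\epsilon t}\le\lambda^{2\epsilon K}$ and $\epsilon$ is arbitrary, $\nn{f_t}=O(\lambda^{0+})$.

By \eqref{two} we also have $\nn{\partial_tG_t}=O(1)$ and $\nn{\partial_x^\beta G_t}=O(t\lambda^{\nu|\beta|})$. The other two bounds now follow from the chain rule.
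\end{proof}

\begin{prop}\label{averaging}
Let $M(t):=\Op(f_t)e^{-it\rho(D)}$. Then $U_\mu(t)\in\fA_t$ and
$$
[M(t)]_t=O(\lambda^{0+}),\qquad[U_\mu(t)-M(t)]_t=O(\lambda^{-\kappa+}).
$$
\end{prop}

\begin{proof}
The first bound follows from Lemma \ref{symbol}. Put $E(t):=(\partial_t+i\rho(D)+B(\mu))M(t)$. We apply this operator to $e^{ik\cdot x}$ and use \eqref{transport}. The result is $E(t)=(E_1+E_2+E_3)e^{-it\rho(D)}$, where
\begin{align*}
E_1&=i\sum_qe^{iq\cdot x}\big(\rho(D+q)-\rho(D)-q\cdot\nabla\rho(D)\big)\widehat f_t(q,D),\\
E_2&=\frac12\sum_q\sum_{|p|\le\lambda^\nu}\widehat b(p)e^{i(q+p)\cdot x}\big(\chi(D+q+p)\chi(D+q)-\chi(D)^2\big)\widehat f_t(q,D),\\
E_3&=\big(B(\mu)-\tfrac12\chi(D)b^\lambda\chi(D)\big)\Op(f_t).
\end{align*}
By Taylor's formula, the brackets in $E_1$ and $E_2$ have $|\cdot|_\lambda$-norms $O(|q|^2/\lambda)$ and $O((|q|+|p|)/\lambda)$ respectively. Lemma \ref{symbol} gives $[E_1]_0+[E_2]_0=O(\lambda^{2\nu-1+})$. By \eqref{B} and \eqref{tail}, $[E_3]_0=O(\lambda^{-\kappa+})$. Since $\kappa\le\nu\le1-2\nu$, we obtain $[E(t)]_t=O(\lambda^{-\kappa+})$.

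Duhamel's formula reads $M=U_\mu+U_\mu*E$, where $*$ is convolution on $[0,t]$. Iterating this Volterra equation gives
$$
U_\mu-M=\sum_{j\ge1}(-1)^jM*E^{*j}.
$$
In each term the durations add up to $t$. For any $\epsilon\in(0,\kappa)$, the $j$-th term thus has $[\cdot]_t$-norm at most $C_\epsilon\lambda^\epsilon(C_\epsilon t\lambda^{\epsilon-\kappa})^j/j!$. Summing over $j$ finishes the proof.
\end{proof}

\section{Proof of the trace formula}\label{sec:tr}

Let $t$ and $W$ be as in Theorem \ref{trace}, and put $\varphi(\mu):=\exp(-(\mu-\lambda)^2/2W^2)$. Let $\mu_j$ be the zeros of $F$ in $\cD$ with $|\Re\mu_j-\lambda|\le\lambda/100$, repeated according to their order. Part (a) of the theorem is Lemma \ref{zeros}, and $|\Im\mu_j|<C_0$ by \eqref{Xinv}. We evaluate one contour integral in two ways.

\subsection{The sum over eigenvalues}
On $\cD$ we have $|F|\le(C\lambda)^{\dim\cE}$, while $|F(\lambda+iC_0)|\ge1$ by \eqref{Xinv}. By Jensen's formula, $F$ has $O(\lambda^d\log\lambda)$ zeros $\zeta$ with $|\zeta-\lambda-iC_0|\le\lambda/20$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Ti}, with the sum taken over these zeros,
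\begin{equation}\label{Landau}
\frac{F'(\mu)}{F(\mu)}-\sum_\zeta\frac1{\mu-\zeta}=O(\lambda^{d-1}\log\lambda)\quad\text{for }|\mu-\lambda-iC_0|\le\frac\lambda{40}.
\end{equation}
In particular there are $O(\lambda^{d+1})$ numbers $\mu_j$.

Consider
$$
h(\mu):=\tr\big(\Pi X(\mu)^{-1}X'(\mu)\chi_1(D)\big).
$$
The operator $B$ vanishes on the frequencies where $\chi=0$, and there $|\rho(k)-\lambda|\ge\lambda/3$. Hence $h-F'/F$ is holomorphic and $O(\lambda^{d-1})$ on $\cD$. Choose $R_\pm\in[\lambda/100,\lambda/50]$ so that $\lambda\pm R_\pm$ are at distance at least $\lambda^{-d}$ from the real parts of all the $\zeta$. Let $\ell$ be the segment from $\lambda-R_-+iC_0$ to $\lambda+R_++iC_0$, and set
$$
\mathcal I:=\frac i{2\pi}\int_\ell\varphi(\mu)e^{-it\mu}h(\mu)\,d\mu.
$$
We move $\ell$ down to $\Im\mu=-C_0-d-1$. On the new segment, $h=O(\lambda^d)$ by \eqref{Xinv} and $|e^{-it\mu}|\le\lambda^{-d-1}$. On the vertical sides, $h$ and $e^{-it\mu}$ are polynomially bounded, by \eqref{Landau} and $t\leq K\log\lambda$, whereas $\varphi=O(e^{-c\lambda^{2\eta}})$. The same bound on $\varphi$ disposes of the enclosed zeros other than the $\mu_j$. Hence
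\begin{equation}\label{side1}
\mathcal I=\sum_j\varphi(\mu_j)e^{-it\mu_j}+O(1).
\end{equation}

\subsection{The sum over frequencies}
On $\ell$ we have $X^{-1}=\int_0^\infty e^{i\mu t'}U_\mu(t')\,dt'$. Since $X'=-i(1+iB')$, this gives
\begin{equation}\label{side2}
\mathcal I=\frac1{2\pi}\int_0^\infty\!\!\int_\ell\varphi(\mu)e^{i\mu(t'-t)}\Theta(\mu,t')\,d\mu\,dt',
\end{equation}
where
$$
\Theta(\mu,t'):=\tr\big(\Pi U_\mu(t')(1+iB'(\mu))\chi_1(D)\big).
$$
The function $\Theta$ is holomorphic in $\mu\in\cD$, and it is $O(\lambda^de^{(C_0-1)t'})$ for all $t'\ge0$.

Let $\Psi$ be holomorphic on $\cD$ with $|\Psi|\le1$. Integration by parts and Cauchy's estimates give, for every $L$ and all $\tau\in\R$,
\begin{equation}\label{window}
\Big|\int_\ell\varphi(\mu)e^{i\mu\tau}\Psi(\mu)\,d\mu\Big|\le C_Le^{-C_0\tau}\big(W(1+W|\tau|)^{-L}+\lambda^{-L}\big).
\end{equation}
The last term accounts for the endpoints of $\ell$. Since $e^{C_0t}\le\lambda^{C_0K}$, the region $|t'-t|\ge1$ contributes $O(\lambda^{-\infty})$ to \eqref{side2}.

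For $|t'-t|\le1$, Proposition \ref{averaging} (with $K+1$ in place of $K$), Lemma \ref{symbol} and \eqref{B} give
$$
\big[U_\mu(t')(1+iB'(\mu))-\Op(f_t)e^{-it'\rho(D)}\big]_{t'}=O\big(\lambda^{0+}(\lambda^{-\kappa}+|t'-t|)\big).
$$
We expand $\Pi$ and apply Proposition \ref{disp}. Each $g\ne\mathrm{id}$ contributes $O(\lambda^{\frac d2+})$, so uniformly on $\cD$,
$$
\Theta(\mu,t')=\frac1{|\cG|}\sum_{k\in\Gamma^*}\chi_1(k)\widehat f_t(0,k)e^{-it'\rho(k)}
+O\big(\lambda^{\frac{d+1}2+}(\lambda^{-\kappa}+|t'-t|)\big).
$$
The remainder is holomorphic in $\mu$. By \eqref{window} and $W^{-1}\le\lambda^{-\kappa}$, it contributes $O(\lambda^{\frac{d+1}2-\kappa+})$ to $\mathcal I$.

In the main term, both integrals in \eqref{side2} can be extended to full lines with error $O(\lambda^{-\infty})$. Fourier inversion then replaces $e^{-it'\rho(k)}$ by $\varphi(\rho(k))e^{-it\rho(k)}$. Let $\psi$ be a smooth cutoff supported in $[\frac23,\frac32]$ and equal to $1$ near $1$. The factor $\varphi(\rho(k))$ is negligible where $\psi(|k|/\lambda)\neq1$. We obtain
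\begin{equation}\label{freq}
\mathcal I=\frac1{|\cG|}\sum_{k\in\Gamma^*}\psi\Big(\frac{|k|}\lambda\Big)\varphi(|k|)\,I_t^\lambda\Big(\frac k{|k|}\Big)e^{-it|k|}+O(\lambda^{\frac{d+1}2-\kappa+}),
\end{equation}
where $I^\lambda_t$ is defined like $I_t$ with $b^\lambda$ in place of $b$.

\subsection{The sum over closed geodesics}
By \eqref{lower} and \eqref{tail},
\begin{equation}\label{Ibounds}
\|I_t^\lambda\|_{C^j(\mathbb S^{d-1})}=O(\lambda^{j\nu+}),\qquad\|I_t^\lambda-I_t\|_{L^\infty}=O(\lambda^{-\kappa+}).
\end{equation}
By Poisson's formula, the sum in \eqref{freq} equals
$$
\frac{|\T|}{(2\pi)^d}\sum_{n\in\Gamma}\int_{\R^d}\psi\Big(\frac{|k|}\lambda\Big)\varphi(|k|)\,I^\lambda_t\Big(\frac k{|k|}\Big)e^{i(n\cdot k-t|k|)}\,dk.
$$
The gradient of the phase has length at least $||n|-t|$, and each derivative of the amplitude gains at least $\lambda^{-1/2}$. Integration by parts shows that the terms with $||n|-t|>1$ contribute $O(\lambda^{-\infty})$ in total.

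There remain $O(t^d)$ terms. In polar coordinates $k=r\theta$, stationary phase \cite[Theorem 7.7.5]{Ho} gives
\begin{multline*}
\int_{\mathbb S^{d-1}}I^\lambda_t(\theta)e^{irn\cdot\theta}d\theta
=\Big(\frac{2\pi}{r|n|}\Big)^{\frac{d-1}2}\sum_\pm e^{\pm i(r|n|-\frac{\pi(d-1)}4)}I_t^\lambda\Big(\pm\frac n{|n|}\Big)\\
+O\big(\lambda^{-\frac{d+1}2}\|I_t^\lambda\|_{C^{d+3}}\big).
\end{multline*}
By \eqref{Ibounds} and the choice of $\nu$, the remainder is $O(\lambda^{-\frac{d-1}2-\frac34+})$. In the radial integral we replace $\psi(r/\lambda)r^{\frac{d-1}2}$ by $\lambda^{\frac{d-1}2}$, at a cost $O(\lambda^{\frac{d-1}2+}W^2/\lambda)$, and we replace $I_t^\lambda$ by $I_t$. It remains to use
$$
\int_\R\varphi(r)e^{ir\tau}dr=\sqrt{2\pi}\,We^{i\lambda\tau-W^2\tau^2/2},\qquad\tau=\pm|n|-t.
$$
The lower sign gives a negligible term. Collecting the errors, including the one in \eqref{freq}, we find
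$$
\mathcal I=c_0W\lambda^{\frac{d-1}2}\Big(S_{t,W}(\lambda)+O\Big(\lambda^{0+}\Big(\frac W\lambda+\lambda^{-\frac34}+\frac{\lambda^{1-\kappa}}W\Big)\Big)\Big).
$$
As $\lambda^{1-2\eta}\le W\le\lambda^{1-\eta}$ and $3\eta\le\kappa$, the error is $O(\lambda^{-\eta+})$. Together with \eqref{side1}, this proves Theorem \ref{trace}. \qed

\section{Proof of the main theorem}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove \eqref{count} for $N^-_\gamma$. We may assume $\gamma\le1$. Fix $\eta\in(0,\kappa/3]$ and put $K_0:=(d+1)/\gamma$. Let $n_0$ be given by Lemma \ref{closed} with $\epsilon=\eta/(4K_0)$. For large $\Lambda$, take
$$
W:=\Lambda^{1-2\eta},\qquad t:=l|n_0|\in\big[K_0\log\Lambda,\ K_0\log\Lambda+|n_0|\big],\quad l\in\mathbb N.
$$
For every $\lambda\in[\Lambda^{1-\eta},\Lambda]$, the hypotheses of Theorem \ref{trace} hold with $K=2K_0$.

\smallskip
\noindent\emph{Step 1: choice of the frequency.}
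The coefficients of the exponential sum $S:=S_{t,W}$ in \eqref{S} are positive and independent of $\lambda$. The term $n=ln_0$ has frequency zero, and its coefficient is at least $\Lambda^{-\eta/3}$ by Lemma \ref{closed}. Since the Fej\'er kernel is non-negative,
$$
\int_{-\Lambda}^\Lambda\Big(1-\frac{|\lambda|}\Lambda\Big)S(\lambda)\,d\lambda\ge\Lambda^{1-\eta/3}.
$$
By \eqref{lower}, $|S|\le S(0)=O(\Lambda^{0+})$. So the range $|\lambda|\le\Lambda^{1-\eta}$ contributes only $O(\Lambda^{1-\eta+})$. As $S(-\lambda)=\overline{S(\lambda)}$, there is $\lambda\in[\Lambda^{1-\eta},\Lambda]$ with $|S(\lambda)|\ge\frac12\Lambda^{-\eta/3}$. This dominates the error in \eqref{TF}, and therefore
\begin{equation}\label{big}
\Big|\sum_j\varphi(\mu_j)e^{-it\mu_j}\Big|\ge\Lambda^{\frac{d+1}2-(d+2)\eta}.
\end{equation}

\smallskip
\noindent\emph{Step 2: counting.}
We have $\varphi(\mu_j)=O(1)$ and $|e^{-it\mu_j}|=e^{t\Im\mu_j}$, where $\Im\mu_j=\Re z_j+A_-/2$. The terms with $\Im\mu_j<-\gamma$ contribute $O(\Lambda^{d+1}e^{-\gamma t})=O(1)$ to \eqref{big}. By Lemma \ref{ess}, $\max_j\Im\mu_j\le o(1)$ as $\Lambda\to\infty$. Each of the other terms is thus $O(\Lambda^{0+})$, and its eigenvalue $z_j$ is counted by $N^-_\gamma(2\Lambda)$. Hence, for all large $\Lambda$,
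$$
N^-_\gamma(2\Lambda)\ge\Lambda^{\frac{d+1}2-(d+3)\eta}.
$$
Letting $\eta\to0$ proves \eqref{count} for $N_\gamma^-$.

\smallskip
\noindent\emph{Step 3: conclusion.}
The spectrum is discrete, so Step 2 and Lemma \ref{ess} give the first equality in \eqref{edges}. In particular $s(a)\ge-A_-/2$, and Lemma \ref{ess} gives $\omega(a)\le s(a)$. This proves \eqref{equality}.

No sign condition on $a$ has been used. Time reversal changes $a$ into $-a$, the eigenvalues $z$ into $-z$, and $A_-$ into $-A_+$. Applying the results above to $-a$ gives the statements about $A_+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a) we have $A_-=0$, and \eqref{edges} applies. For (b), by \eqref{edges} it suffices to show that $A_-<A_+$ when $a$ is not constant. Choose $q\ne0$ with $\widehat a(q)\ne0$. Since $d\ge2$, there is $n\in\Gamma\setminus\{0\}$ with $q\cdot n=0$. The function $x\mapsto\int_0^1a(x+sn)\,ds$ takes its values in $[A_-,A_+]$. Its Fourier coefficient at $q$ is $\widehat a(q)$, so it is not constant.
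\end{proof}

\appendix
\section{Proof of Proposition \ref{disp}}\label{app}

It suffices to treat an elementary operator $T=e^{iq\cdot x}m(D)e^{-i\Phi(D)}$. Write $g(x)=Ox+v$ with $O$ orthogonal, allowing $g=\mathrm{id}$. Then
\begin{equation}\label{sum}
\tr(g^*T\chi_1(D))=\sum_{\substack{k\in\Gamma^*\\O^T(k+q)=k}}e^{i(k+q)\cdot v}\chi_1(k)m(k)e^{-i\Phi(k)}.
\end{equation}
Let $V:=\ker(O^T-\mathrm{Id})$ and $r:=\dim V$. We have $r=d$ for $g=\mathrm{id}$, and $r\le d-1$ otherwise, because $\cG$ contains no non-trivial translation. Since $O^T$ preserves $\Gamma^*$, the set $\Gamma^*\cap V$ is a lattice in $V$. The range of summation in \eqref{sum} is empty or is a coset $k_0+\Gamma^*\cap V$. We show that the sum is $O(t^C\lambda^{\frac{r+1}2}|m|_\lambda)$, which gives both assertions. The case $r=0$ is trivial, so let $r\ge1$.

\smallskip
\noindent\emph{Convexity.}
We have $\Phi(k)=t\lambda\Phi_0(k/\lambda)$, where $\Phi_0$ is a convex combination of translates of $\rho_0$. Thus the derivatives of $\Phi_0$ of order at least two are bounded, uniformly in the choice of $T$. By \eqref{hess}, at any point $\Phi_0''\ge c_1(\mathrm{Id}-H)$, where $H$ is a non-negative matrix of trace one. At most one eigenvalue of $H$ exceeds $\frac12$, so $\Phi_0''\ge c_1/2$ on some hyperplane. By the bound on third derivatives, $\Phi_0''\ge c_1/4$ on the same hyperplane throughout a ball of fixed small radius.

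Using a partition of unity with $O(1)$ elements, we may therefore replace $\chi_1$ by a cutoff supported in a ball $\mathcal B$ of radius $c\lambda$ with the following property. There is a subspace $V'\subset V$ of dimension $r-1$ such that
\begin{equation}\label{convex}
\Phi''(k)\ge\frac{c_1}{4\lambda}\quad\text{on }V',\qquad k\in\mathcal B.
\end{equation}
Here we have used $t\ge1$.

\smallskip
\noindent\emph{Poisson summation.}
By Poisson's formula on $k_0+V$, the sum is bounded by a constant times the sum of the moduli of integrals over $k_0+V$. These have the same amplitude, and their phases are
$$
\phi_n(k)=(n+v)\cdot k-\Phi(k),
$$
where $n$ runs over the lattice dual to $\Gamma^*\cap V$ in $V$. In the variable $y=\lambda^{-1/2}k$, the amplitude is $O(|m|_\lambda)$ in $C^N$, and the derivatives of $\phi_n$ of orders $2$ to $N+1$ are $O(t)$. We integrate by parts $N$ times with the operator
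$$
\frac{1-i\nabla_y\phi_n\cdot\nabla_y}{1+|\nabla_y\phi_n|^2},
$$
all gradients being taken along $V$. The $n$-th integral is then bounded by
\begin{equation}\label{ibp}
Ct^C|m|_\lambda\int_{\mathcal B\cap(k_0+V)}\big(1+\lambda^{1/2}|\nabla_V\phi_n(k)|\big)^{-N}dk.
\end{equation}

If $k,k'\in\mathcal B$ and $k-k'\in V'$, then \eqref{convex} gives
$$
|\nabla_{V}\phi_n(k)-\nabla_{V}\phi_n(k')|\ge\frac{c_1|k-k'|}{4\lambda}.
$$
On a slice parallel to $V'$, compare with a point at which $|\nabla_V\phi_n|$ is minimal. This shows that the integral over the slice is $O(\lambda^{\frac{r-1}2})$. The remaining variable ranges over an interval of length $O(\lambda)$, so the integral in \eqref{ibp} is $O(\lambda^{\frac{r+1}2})$ for every $n$.

Finally, $\nabla\Phi$ varies by $O(t)$ on $\mathcal B$. Hence there is $n_*\in V$ such that, for all but $O(t^r)$ values of $n$, we have $|\nabla_V\phi_n|\ge\frac12|n-n_*|\ge1$ on $\mathcal B$. The integrals in \eqref{ibp} for these $n$ add up to $O(\lambda^{r-N/2})=O(1)$. This completes the proof. \qed

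\end{document}
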